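\documentclass[11pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\ee}{\varepsilon}
\newcommand{\dd}{\partial}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\divv}{div}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\psca}[1]{\langle#1\rangle}
\renewcommand{\qedsymbol}{$\blacksquare$}

\begin{document}

\title[Global existence for MHD with large flux]{Global strong solutions of the magnetohydrodynamic system in toroidal vessels with large magnetic flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

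\begin{abstract}
We consider the incompressible, viscous and resistive magnetohydrodynamic (MHD) system in a smooth bounded domain of $\RR^3$ with a no-slip, perfectly conducting wall. In a solid torus, the magnetic flux is conserved and is carried by a harmonic field. Assuming that this field has no zeros, and no hyperbolic closed field line on the wall, we prove that arbitrarily large $H^1$ data generate a global strong solution as soon as the flux is large enough. The vessel need not have any symmetry, the field lines may be chaotic inside it, and the viscosity and the resistivity are arbitrary positive numbers.
\end{abstract}
\maketitle

\section{Introduction}

Tokamaks and stellarators hold a conducting fluid in a toroidal vessel threaded by a strong magnetic field. Such a field is expected to make the motion almost two-dimensional, in the planes orthogonal to the field lines. Since two-dimensional viscous flows are regular, one may ask whether a strong field prevents the formation of singularities.

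In this paper, we study this question for the classical initial-boundary value problem of MHD. Let $\Omega\subset\RR^3$ be a smooth bounded domain with outer normal $\nn$, and let $\nu,\eta>0$. The velocity $u$, the magnetic field $B$ and the total pressure $p$ satisfy
\begin{equation}\label{MHD}
\left\{
\begin{aligned}
&\dd_tu-\nu\Delta u+u\cdot\nabla u-B\cdot\nabla B=-\nabla p,\\
&\dd_tB-\eta\Delta B+u\cdot\nabla B-B\cdot\nabla u=0,\\
&\divv u=\divv B=0,\\
&u=0,\quad B\cdot\nn=0,\quad \curl B\times\nn=0\quad\text{on }\dd\Omega .
\end{aligned}
\right.
\end{equation}
Let $\NN$ be the finite-dimensional space of harmonic fields, that is, of smooth fields which are curl free, divergence free and tangent to $\dd\Omega$. The orthogonal projection of $B$ on $\NN$ is conserved. We fix $h\in\NN$ and write
$$B=\mu h+b,\qquad \mu\in\RR,\quad b\perp\NN .$$
If $\Omega$ is a solid torus, then $\NN=\RR h$. In that case every magnetic field has this form, and $\mu$ is proportional to its flux through a cross-section. Setting $\dd_h=h\cdot\nabla$ and $S=\nabla h$, which is a symmetric matrix, and modifying the pressure, we get
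\begin{equation}\label{MHDmu}
\left\{
\begin{aligned}
&\dd_tu-\nu\Delta u+u\cdot\nabla u-b\cdot\nabla b-\mu(\dd_hb+Sb)=-\nabla p,\\
&\dd_tb-\eta\Delta b+u\cdot\nabla b-b\cdot\nabla u-\mu(\dd_hu-Su)=0,
\end{aligned}
\right.
\end{equation}
with the constraints and boundary conditions of \eqref{MHD}.

Global weak solutions and local strong solutions of \eqref{MHD}, the latter being global for small data, go back to Duvaut and Lions \cite{DL} and to Sermange and Temam \cite{ST}. Kozono, Shimizu and Yanagisawa proved that harmonic fields are exponentially stable equilibria (see the account in \cite{HS}).

The known effects of a strong field on regularity mostly concern constant fields. In the whole space, Bardos, Sulem and Sulem \cite{BSS} obtained global ideal solutions from the separation of the two families of Alfv\'en waves. Dissipation was included in \cite{HXY,CL,WZ}, and large data at small Alfv\'en number are studied in \cite{CCJL,JRZ}. In a bounded region the waves do not separate, and the result of \cite{XZ} on periodic boxes requires a large box and small energy. Mahalov, Nicolaenko and Golse \cite{MNG} proved regularity on long time intervals for ideal flows in cylinders with large vorticity and large field. They average over resonances, as is done for rotating fluids \cite{BMN,CDGGbook}, and this relies on explicit knowledge of the waves. For the derivation of reduced models in a strong field, we refer to \cite{Gui,BC}. To our knowledge, global regularity of \eqref{MHD} for large data and large flux has not been proved before, even in an axisymmetric torus.

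We make two assumptions on $h$.
\begin{itemize}
\item[(H1)] The field $h$ does not vanish in $\overline\Omega$.
\item[(H2)] No closed field line of $h$ lying on $\dd\Omega$ is hyperbolic for the flow of $h$ on $\dd\Omega$. In other words, the return map of this surface flow has derivative of modulus one at every closed orbit.
\end{itemize}
Our main result is the following.

\begin{thm}[\bf Global existence for large flux]\label{main}
Assume {\rm(H1)} and {\rm(H2)}. For any $M\geq1$, there exists $\mu_0>0$ with the following property. Let $|\mu|\geq\mu_0$, and let $u_0\in H^1_0(\Omega)^3$ and $b_0\in H^1(\Omega)^3$ be divergence free, with $b_0\cdot\nn=0$, $b_0\perp\NN$ and $\norm{(u_0,b_0)}_{H^1}\leq M$. Then the system \eqref{MHD} with data $(u_0,\mu h+b_0)$ has a unique global strong solution,
$$(u,b)\in C([0,\infty);H^1)\cap L^2_{loc}([0,\infty);H^2),$$
which is smooth for $t>0$. Moreover, with $C=C(\Omega,h,\nu,\eta)$,
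\begin{equation}\label{unif}
|\mu|^{-1}\norm{\dd_t(u,b)}_{L^2}+\norm{h\cdot\nabla(u,b)}_{L^2}\leq Ce^{CM^4}\qquad\text{for }t\geq\mu^{-2}.
\end{equation}
\end{thm}

Both assumptions hold in every solid torus of revolution whose closure avoids the axis, where $h=e_\theta/r$. Assumption (H2) also holds whenever the field lines on the wall have an irrational rotation number. The theorem thus applies to any nonvanishing vacuum field inside an irrational flux surface, whatever islands or chaotic regions this surface encloses. For knotted examples, recall that the harmonic field of a thin tube has no zeros, and that its rotation number on the wall is close to the total torsion of the core curve \cite{EP}. We do not know whether (H2) can be removed. The threshold $\mu_0$ comes from a compactness argument and is not explicit.

The proof uses no spectral information on the large operator in \eqref{MHDmu}. This operator commutes with neither the Stokes operator nor the space derivatives, so we estimate the time derivative, as in \cite{Lad}. It controls the derivative along the field lines, and this allows anisotropic estimates in the spirit of \cite{CDGG}. The critical length across the field is $\ee=|\mu|^{-1/2}$, the distance covered by diffusion while a wave crosses the vessel. At scales much larger than $\ee$, the two families of waves pass quickly through each other. This gives a bilinear estimate which, as in dimension two, involves only the energy. At scale $\ee$ this estimate fails, and chaotic field lines can bring energy to that scale. We show that such energy never concentrates in a tube of radius $\ee$, by means of a Liouville theorem along a field line.

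The paper is organized as follows. Section \ref{se:loc} contains the local theory and the estimate along the field lines. Concentration is excluded in Section \ref{se:conc}. In Section \ref{se:glo}, we establish the bilinear estimate and prove Theorem \ref{main}. Three technical lemmas are gathered in the appendix.

\section{Local solutions and first estimates}\label{se:loc}

Replacing $h$ by $-h$ if necessary, we take $\mu\geq1$, and we set $\ee=\mu^{-1/2}$. We write $\norm{\cdot}$ and $\psca{\cdot,\cdot}$ for the $L^2$ norm and scalar product. The constants $c$, $C$ and those implied by $\lesssim$ depend only on $\Omega,h,\nu,\eta$, unless otherwise stated.

\subsection{Functional setting and local existence}

Let $\HH$ be the space of divergence free $L^2$ fields tangent to $\dd\Omega$. The Leray projector $\PP$ onto $\HH$ is bounded on $H^1$. We set $\VV_1=\HH\cap H^1_0$ and $\VV_2=\HH\cap H^1$. Let $A_1$ be the Stokes operator, and let $A_2=\curl\curl$, defined on the fields $b\in\VV_2\cap H^2$ such that $\curl b\times\nn=0$. We use the standard estimates (see \cite{Tem,FT,ST})
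$$\norm{v}_{H^1}\lesssim\norm{\curl v}+\norm{v}\quad(v\in\VV_2),\qquad \norm{v}_{H^2}\lesssim\norm{A_kv}+\norm{v}\quad(v\in D(A_k)).$$
The term $\norm v$ can be dropped if $v\in\VV_1$ or $v\perp\NN$. For $\varphi\in\VV_2$ and $\psi\in H^1$, we have
\begin{equation}\label{Green}
\psca{A_1u,\varphi}=\psca{\curl u,\curl\varphi}+\int_{\dd\Omega}(\nn\times\curl u)\cdot\varphi,\qquad
\psca{A_2b,\psi}=\psca{\curl b,\curl\psi}.
\end{equation}
Boundary integrals are estimated by $\norm f_{L^2(\dd\Omega)}^2\lesssim\norm f\norm f_{H^1}$.

For $v\in\VV_2$, let
$$Xv=\curl(v\times h)=\dd_hv-Sv,\qquad Kv=2\PP(Sv),\qquad X^*v=-Xv-Kv .$$
Since $h$ is tangent to $\dd\Omega$, the operator $X$ maps $\VV_2$ into $\HH$, and $\VV_k\cap H^2$ into $\VV_k$. The operator $K$ is symmetric on $\HH$ and bounded on $L^2$ and $H^1$. As $\dd_h$ is skew-symmetric, $\psca{Xv,\varphi}=\psca{v,X^*\varphi}$ on $\VV_2$. Moreover, $\curl Xv-\dd_h\curl v$ contains at most one derivative of $v$, so
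\begin{equation}\label{Lie}
|\psca{\curl Xv,\curl\varphi}+\psca{\curl v,\curl X\varphi}|\lesssim\norm v_{H^1}\norm\varphi_{H^1}\qquad(v,\varphi\in H^2).
\end{equation}
With $W=(u,b)$, the system \eqref{MHDmu} reads
\begin{equation}\label{sys}
\left\{
\begin{aligned}
&\dd_tu+\nu A_1u+\mu X^*b=F_1:=\PP(b\cdot\nabla b-u\cdot\nabla u),\\
&\dd_tb+\eta A_2b-\mu Xu=F_2:=b\cdot\nabla u-u\cdot\nabla b .
\end{aligned}
\right.
\end{equation}

For fixed $\mu$, the terms containing $\mu$ are of lower order, and the classical local theory \cite{ST} applies. For data in $\VV_1\times(\VV_2\cap\NN^\perp)$, there is a unique strong solution on a maximal interval $[0,T^*)$. It is smooth up to the boundary for $t>0$, and $\norm{W}_{H^1}$ is unbounded if $T^*<\infty$. It satisfies $b\perp\NN$ and
\begin{equation}\label{energy}
\frac12\frac d{dt}\norm W^2+\nu\norm{\curl u}^2+\eta\norm{\curl b}^2=0 .
\end{equation}

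Throughout the paper, a dot denotes the rescaled time derivative: $\dot W=\mu^{-1}\dd_tW$. Testing \eqref{sys} with $(A_1u,A_2b)$ gives
$$\frac d{dt}\big(\norm{\curl u}^2+\norm{\curl b}^2\big)+c\norm W_{H^2}^2\lesssim\mu^2\norm W_{H^1}^2+\norm W_{H^1}^6 .$$
If $\mu\geq M^2$, then $\norm W_{H^1}\lesssim M$ on an interval $[0,c\mu^{-2}]$ with $c\leq1$, and the integral of $\norm W_{H^2}^2$ over this interval is $\lesssim M^2$. So there is $t_0\in(0,\mu^{-2}]$ with $\norm{W(t_0)}_{H^2}\lesssim M\mu$, and \eqref{sys} yields $\norm{\dot W(t_0)}\lesssim M$. We take $t_0$ as the new origin of time and multiply $M$ by a constant. From now on, $W$ is smooth on $[0,T^*)\times\overline\Omega$, and
\begin{equation}\label{init}
\norm{W(0)}_{H^1}+\norm{\dot W(0)}\leq M,\qquad\norm{W(t)}\leq M,\qquad\int_0^{T^*}\norm W_{H^1}^2\,dt\lesssim M^2 .
\end{equation}

\subsection{Flow boxes and a priori assumptions}

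Let $\phi_s$ be the flow of $h$ on $\overline\Omega$. By (H1), we can cover $\overline\Omega$ by finitely many flow boxes
$$\Phi(s,y)=\phi_s(\Phi(0,y)),\qquad|s|<s_0,\quad y\in\Sigma .$$
Here $\Sigma$ is a disc, or a half-disc in $\{y_2\geq0\}$ whose diameter is mapped into $\dd\Omega$. We choose the coordinates $y$ so that the flux of $h$ through the section is $dy_1dy_2$. Then $\Phi$ preserves volumes, and $\dd_h$ becomes $\dd_s$. The formula defines $\Phi$ for all $s\in\RR$, and $\Phi$ is injective on every strip $|s-s_1|<s_0$.

We fix smooth cut-off functions $\chi_i$, supported in these boxes, with $\sum\chi_i^2=1$. For a function $f$ on $\Omega$, let $f_i$ be $(\chi_if)\circ\Phi$, extended to $\RR^3$ by zero and, in the case of a half-disc, by even reflection in $y_2$. Vector fields are always treated through their Cartesian components. We have $\norm{f_i}_{H^1}\lesssim\norm f_{H^1}$ and $\norm{\dd_sf_i}\lesssim\norm f+\norm{\dd_hf}$. We denote by $\norm{\cdot}_{p,q}$ the norm of $L^p_s(L^q_y)$, and we put $\norm f_{p,q}=\sum_i\norm{f_i}_{p,q}$. The inequalities which we need for these norms are stated in Lemma \ref{le:aniso}.

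Let $L\geq M$, $N>0$ and $T<T^*$. We work under the a priori assumption
\begin{equation}\label{boot}
\norm{\dot W(t)}\leq L,\qquad\norm{\dd_hW(t)}\leq N\qquad(0\leq t\leq T).
\end{equation}
Constants denoted by $C_*$ may also depend on $M,L,N$, but never on $\mu$ or $T$. Concentration at scale $\ee$ is measured by
$$\sigma=\sup_{0\leq t\leq T}\ee^{1/3}\norm{W(t)}_{\infty,3}.$$
H\"older's inequality and \eqref{A1} give, for any $f\in H^1$,
\begin{equation}\label{prod}
\norm{|W||f|}\lesssim\norm W_{\infty,3}\norm f_{2,6}\lesssim\sigma\ee^{-1/3}\norm f^{1/3}\norm f_{H^1}^{2/3}.
\end{equation}
Finally, we set $V=(v,w)=(Xu,X^*b)\in\VV_1\times\VV_2$. The difference between $V$ and $(\dd_hu,-\dd_hb)$ is controlled by $W$, both in $L^2$ and in $H^1$.

\begin{lem}\label{le:first}
Under \eqref{init} and \eqref{boot}, we have $\sigma\leq C_*$ and, on $[0,T]$,
\begin{gather}
\norm W_{H^1}\lesssim L/\ee,\qquad\norm W_{\infty,4}^2+\norm W_{L^4}^2\leq C_*\norm W_{H^1},\label{H1}\\
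\norm W_{H^2}+\norm{|W||\nabla W|}\lesssim\mu\big((1+\sigma^3)L+\norm V\big)\leq C_*\mu,\qquad\norm{\nabla p}\leq C_*\mu .\label{H2}
\end{gather}
\end{lem}

\begin{proof}
By \eqref{energy}, $\norm W_{H^1}^2\lesssim\mu\norm{\dot W}\norm W\leq\mu L^2$. The bound on $\sigma$ and the rest of \eqref{H1} follow from \eqref{A1}, \eqref{A2} and $\norm W_{L^4}^2\lesssim\norm W_{\infty,4}\norm W_{2,4}$. Next, \eqref{sys} and \eqref{prod} give
$$\norm W_{H^2}\lesssim\mu(L+\norm V)+\norm{|W||\nabla W|},\qquad\norm{|W||\nabla W|}\lesssim\sigma\ee^{-1/3}\norm W_{H^1}^{1/3}\norm W_{H^2}^{2/3}.$$
Young's inequality proves the first part of \eqref{H2}. The pressure is then estimated from \eqref{MHDmu}.
\end{proof}

\subsection{The derivative along the field lines}

\begin{prop}\label{pr:par}
There exists $C_0$, independent of $M,L,N$, such that \eqref{init}, \eqref{boot} and $\sigma\leq1$ imply $\norm{\dd_hW}\leq C_0L$ on $[0,T]$.
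\end{prop}

\begin{proof}
We test the two equations of \eqref{sys} with $X^*v$ and $Xw$. The terms containing $\mu$ cancel, and we obtain
$$\frac12\frac d{dt}\norm V^2+\nu\psca{A_1u,X^*v}+\eta\psca{A_2b,Xw}=\psca{F_1,X^*v}+\psca{F_2,Xw}.$$
Since $Xv\in\VV_1$ and $Xb=-w-Kb$, it follows from \eqref{Green} and \eqref{Lie} that
\begin{align*}
\psca{A_1u,X^*v}&=\norm{\curl v}^2+O\big(\norm u_{H^1}\norm v_{H^1}+\norm u_{H^2}\norm v\big),\\
\psca{A_2b,Xw}&=\norm{\curl w}^2+O\big(\norm b_{H^1}\norm w_{H^1}\big).
\end{align*}
The test functions belong to $\HH$, so we may drop $\PP$ and write the nonlinear terms as $\divv Q$, where $Q$ is quadratic in $W$ and has zero normal trace. Integrating by parts twice, we get $|\psca{\divv Q,\dd_hV}|\lesssim(\norm Q+\norm{\dd_hQ})\norm V_{H^1}$, and the same bound holds for each block of $Q$ and $V$. By \eqref{prod}, the nonlinear terms are therefore bounded by a constant times
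$$\ee^{-1/3}(\norm V+M)^{1/3}\big(\norm V_{H^1}+\norm W_{H^1}\big)^{5/3}+\norm{|W||\nabla W|}\,\norm V .$$
Lemma \ref{le:first} and Young's inequality now yield
\begin{equation}\label{par1}
\frac d{dt}\norm V^2+c\norm V_{H^1}^2\lesssim\mu\big(\norm V^2+L^2\big).
\end{equation}

To absorb $\mu\norm V^2$, we use the equations once more:
$$v=\dot b+\ee^2(\eta A_2b-F_2),\qquad w=-\dot u-\ee^2(\nu A_1u-F_1).$$
By \eqref{prod} and \eqref{H1}, the expressions in parentheses are bounded in $\VV_1^*$ by $C(\norm W_{H^1}+\norm W_{L^4}^2)\lesssim L/\ee$. We apply Lemma \ref{le:res} with $\rho=\kappa\ee$, where $0<\kappa\leq1$, to both components of $V$. It gives $\norm{R_\rho V}\lesssim L/\kappa$ and $\norm{V-R_\rho V}\lesssim(\kappa\ee\norm V\norm V_{H^1})^{1/2}$. Hence
$$\mu\norm V^2\lesssim\kappa^2\norm V_{H^1}^2+\kappa^{-2}\mu L^2 .$$
Taking for $\kappa$ a small constant, we deduce from \eqref{par1} that $\frac d{dt}\norm V^2+\mu\norm V^2\lesssim\mu L^2$. Since $\norm{V(0)}\lesssim M\leq L$, the proposition follows.
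\end{proof}

\section{Absence of concentration at the critical scale}\label{se:conc}

The assumption (H2) is used only in this section, whose aim is the following result.

\begin{prop}\label{pr:conc}
Given $M,L,N$ and $\sigma_0>0$, there exists $\mu_1$ such that, if $\mu\geq\mu_1$, every smooth solution satisfying \eqref{init} and \eqref{boot} on some interval $[0,T]$ satisfies $\sigma\leq\sigma_0$.
\end{prop}

We argue by contradiction. Suppose that there are $\mu_n\to\infty$, solutions $W_n$ satisfying \eqref{init} and \eqref{boot}, and times $t_n$ in the corresponding intervals, such that $\ee_n^{1/3}\norm{W_n(t_n)}_{\infty,3}>\sigma_0$. We extract subsequences without further mention.

\subsection{The limit system}

For some fixed $i$, the functions $g_n(s,Y)=\ee_n(W_n)_i(t_n,s,\ee_nY)$ are bounded from below in $L^\infty_sL^3_Y$. They are bounded in $H^1(\RR^3)$ by \eqref{boot} and \eqref{H1}. According to \eqref{A3}, there are unit squares $Q_n$ for which $\norm{g_n}_{L^2(\RR\times Q_n)}$ is bounded from below. Thus we find points $y_n\to y_\infty$ of $\Sigma$, lying in the projection of the support of $\chi_i\circ\Phi$, such that a fixed amount of energy of $W_n(t_n)$ lies in the tube $|s|<s_0$, $|y-y_n|\leq2\ee_n$.

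If $\Sigma$ is a half-disc and $(y_n)_2/\ee_n$ is bounded, we replace $y_n$ by its projection on $\{y_2=0\}$ and set $\Pi=\{Y_2>0\}$. Otherwise, we set $\Pi=\RR^2$. For $-\mu_nt_n\leq\tau\leq0$ and $s\in\RR$, let
$$\Phi_n(s,Y)=\Phi(s,y_n+\ee_nY),\qquad U_n(\tau,s,Y)=\ee_nW_n\big(t_n+\ee_n^2\tau,\Phi_n(s,Y)\big).$$
Under $\Phi_n$, the operator $\ee_n\nabla$ becomes $\DD_n=\ee_nk_n^0\dd_s+k_n^1\dd_{Y_1}+k^2_n\dd_{Y_2}$, where the $k_n^j$ are the rows of $(D\Phi)^{-1}$. The coefficients of $\DD_n$ converge, locally uniformly with their derivatives, to those of
$$\DD=k^1(s)\dd_{Y_1}+k^2(s)\dd_{Y_2}.$$
Here $k^1(s)$ and $k^2(s)$ are the last two rows of $(D\Phi)^{-1}(s,y_\infty)$. As $\Phi$ preserves volumes,
\begin{equation}\label{cross}
k^1\times k^2=\pm h,\qquad k^2=\pm\,\dd_s\Phi\times\dd_{y_1}\Phi\qquad\text{at }(s,y_\infty).
\end{equation}

Let $\pi_n$ be $\ee_n^3\nabla p_n$, written in the new variables. On each strip $|s-s_1|<s_0$, Lemma \ref{le:first} shows that $U_n$, $\dd_\tau U_n$, $\dd_sU_n$, $\DD_nU_n$ and $\pi_n$ are bounded in $L^\infty_\tau(L^2)$. By \eqref{init} and \eqref{H1}, we also have on such a strip
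\begin{equation}\label{finite}
\iiint\big(|\DD_nU_n|^2+|U_n|^4\big)\,d\tau\,ds\,dY\leq\int_0^{t_n}\big(\norm{\nabla W_n}^2+\norm{W_n}_{L^4}^4\big)\,dt\leq C_* .
\end{equation}
We extend $U_n$ to $\tau<-\mu_nt_n$ as a constant function of $\tau$. By Rellich's and Ascoli's theorems, $U_n$ converges to some $U$ in $C_{loc}((-\infty,0];L^2_{loc}(\RR\times\overline\Pi))$, and by construction
\begin{equation}\label{nonzero}
U(0)\neq0 .
\end{equation}
If $\mu_nt_n\to\tau_0<\infty$, then $U=0$ for $\tau\leq-\tau_0$. Indeed, $W_n(0)$ is bounded in $L^6$, and the image of a bounded set under $\Phi_n$ has volume $O(\ee_n^2)$. In all cases, $U$ inherits the above bounds on $(-\infty,0]$.

In the rest of this section, we write $U=(u,b)$ and $S=S(\Phi(s,y_\infty))$, and $(\cdot,\cdot)$ is the scalar product of $L^2(\Pi)$. For almost every $(\tau,s)$, we have $U\in H^1(\Pi)$ and $\DD\cdot u=\DD\cdot b=0$. On $\dd\Pi$, we have $u=0$ and $b\cdot k^2=0$. We pass to the limit in \eqref{MHDmu}, using \eqref{Green} for the second equation. For almost every $(\tau,s)$, this gives
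\begin{equation}\label{limit}
\begin{aligned}
&(\dd_\tau u-\dd_sb-Sb+u\cdot\DD u-b\cdot\DD b,\varphi)+\nu(\DD u,\DD\varphi)=0,\\
&(\dd_\tau b-\dd_su+Su+u\cdot\DD b-b\cdot\DD u,\psi)+\eta(\DD\times b,\DD\times\psi)=0,
\end{aligned}
\end{equation}
for all $\psi\in H^1(\Pi)$ and all $\varphi\in H^1_0(\Pi)$ with $\DD\cdot\varphi=0$.

Let us explain why the pressure disappears. For fixed $s$, a linear change of variables turns $\DD$ into the Euclidean gradient on the plane $h^\perp$. The weak limit $\pi$ of $\pi_n$ belongs to $L^2(\Pi)$ and satisfies $\DD\times\pi=0$. So $\pi\cdot h$ is constant, hence zero, and $\pi$ is a gradient in that plane. It follows that $(\pi,\varphi)=0$.

\subsection{Recurrence of the field line}

The field line may come back to the tube, so we distinguish two cases.

\smallskip
\noindent\emph{Case 1: for every $R$, the map $\Phi_n$ is injective on $\{|s|\leq R,\ |Y|\leq R\}$ for large $n$.} Then \eqref{finite} holds on these sets, with a constant independent of $R$. We put $I=\RR$.

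\smallskip
\noindent\emph{Case 2: otherwise.} There are bounded sequences $\ell_n\geq2s_0$, $Y_n$ and $Y_n'$ such that $\Phi_n(\ell_n,Y_n)=\Phi_n(0,Y_n')$. If $\ell=\lim\ell_n$, then $\Phi(\ell,y_\infty)=\Phi(0,y_\infty)$. For $y$ near $y_\infty$, we can therefore write
$$\Phi(s+\ell,y)=\Phi(s+\vartheta(y),G(y)),\qquad\vartheta(y_\infty)=0,\quad G(y_\infty)=y_\infty ,$$
where $\vartheta$ is smooth and $G$ is a smooth area-preserving map. By injectivity in the flow box, $G(y_n+\ee_nY_n)=y_n+\ee_nY_n'$. Hence the maps $Y\mapsto(G(y_n+\ee_nY)-y_n)/\ee_n$ converge in $C^1_{loc}$ to an area-preserving affine bijection $G_\infty$ of $\Pi$, with linear part $DG(y_\infty)$. We conclude that
\begin{equation}\label{per}
U(\tau,s+\ell,Y)=U(\tau,s,G_\infty(Y)),\qquad k^j(s)=\sum_{l=1}^2\dd_lG^j(y_\infty)\,k^l(s+\ell).
\end{equation}
We put $I=[0,\ell]$, which is covered by finitely many strips.

\smallskip
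In both cases, we have obtained
\begin{equation}\label{total}
\DD U\in L^2\big((-\infty,0)\times I\times\Pi\big),\qquad U\in L^4\big((-\infty,0)\times I\times\Pi\big).
\end{equation}

\subsection{A Liouville theorem}

We now show that $U=0$, by proving that no energy can come from $\tau=-\infty$ or from $s=\pm\infty$.

If $\Pi=\RR^2$, let $\xi\in\RR^2$ be the Fourier variable dual to $Y$, and set $a(s,\xi)=|\xi_1k^1+\xi_2k^2|^2$. If $\Pi$ is the half-plane, let $\xi\in\RR$ be dual to $Y_1$, and set $a(s,\xi)=\xi^2|k^1\times k^2|^2/|k^2|^2$. In the latter case, $a/\xi^2$ is the squared length of the component of $k^1$ orthogonal to $k^2$. So in both cases, for every $f\in H^1(\Pi)$,
\begin{equation}\label{symb}
(a(s,D)f,f)\leq\norm{\DD f}^2_{L^2(\Pi)}.
\end{equation}
We claim that, for almost every $\xi$,
\begin{equation}\label{div}
\int_0^{\infty}a(s,\xi)\,ds=\int_{-\infty}^0a(s,\xi)\,ds=\infty .
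\end{equation}
In the plane, the vectors $\xi$ for which one given integral converges form a subspace. This subspace is not $\RR^2$, because $|k^1||k^2|\geq\min|h|>0$ by \eqref{cross}. In the half-plane, \eqref{cross} shows that $|k^2(s)|/|k^2(0)|$ is the Jacobian of $\phi_s$ on the surface $\dd\Omega$, and \eqref{div} follows from Lemma \ref{le:wall}.

Let $\theta=\min(\nu,\eta)$. For $j\geq1$, we define
$$\zeta_j(s,\xi)=\inf_{s'\in\RR}\,\min\Big\{1,\ j\,a(s',\xi)+\theta\Big|\int_s^{s'}a(s'',\xi)\,ds''\Big|\Big\}.$$
This function is even in $\xi$ and satisfies
$$0\leq\zeta_j\leq\min(1,ja),\qquad|\dd_s\zeta_j|\leq\theta a .$$
For $\xi\neq0$, the function $a(\cdot,\xi)$ is continuous and positive. Hence \eqref{div} implies that $\zeta_j\to1$ almost everywhere as $j\to\infty$.

The multiplier $Z=\zeta_j(s,D)$ commutes with $\DD$ and preserves the boundary conditions. We may thus take $\varphi=Zu$ and $\psi=Zb$ in \eqref{limit}. The terms containing $S$ cancel. Since $b$ is divergence free and tangent to the flat boundary, $(\DD\times b,\DD\times Zb)=(\DD b,Z\DD b)$. With $e=(U,ZU)\geq0$ and $f=(u,Zb)$, we obtain
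\begin{equation}\label{flux}
\tfrac12\dd_\tau e-\dd_sf+\nu(\DD u,Z\DD u)+\eta(\DD b,Z\DD b)=-(u,(\dd_sZ)b)+(Q(U),Z\DD U).
\end{equation}
Here $Q(U)$ is the quadratic tensor which puts the nonlinear terms in divergence form. The usual cancellation gives $(Q(U),\DD U)=0$.

By \eqref{symb}, both $e$ and $|f|$ are at most $j\norm{\DD U}^2_{L^2(\Pi)}$. They are therefore integrable on $(-\infty,0)\times I$. In Case 2, \eqref{per} shows that composition with $G_\infty$ conjugates $a(s,D)$ to $a(s+\ell,D)$, and hence $Z(s)$ to $Z(s+\ell)$. So $f$ is then $\ell$-periodic.

We integrate \eqref{flux} over $(-\infty,0)\times I$, using slowly varying cut-off functions in the unbounded directions. The term $\dd_sf$ contributes zero, and $\dd_\tau e$ gives a nonnegative contribution. Using \eqref{symb} for the term with $\dd_sZ$, we get
$$\theta\iint(\DD U,Z\DD U)\,ds\,d\tau\leq\frac\theta2\iint\norm{\DD U}^2_{L^2(\Pi)}\,ds\,d\tau+\iint(Q(U),Z\DD U)\,ds\,d\tau .$$
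Now let $j\to\infty$. By \eqref{total} and dominated convergence, the last integral tends to zero, and we find $\DD U=0$. Since $U(\tau,s,\cdot)\in L^2(\Pi)$, this gives $U=0$ for $s\in I$, and then for all $s$ by \eqref{per} in Case 2. As $U$ is continuous in $\tau$, this contradicts \eqref{nonzero}. Proposition \ref{pr:conc} is proved. \qed

\section{Global existence when the flux is large}\label{se:glo}

It remains to estimate $\dot W$. The Els\"asser variables $z^\pm=u\pm b\in\VV_2$ satisfy
\begin{equation}\label{Els}
\dd_tz^\pm\mp\mu Xz^\pm=\mu Kb+E^\pm,\qquad E^\pm=-\nu A_1u\mp\eta A_2b-\PP(z^\mp\cdot\nabla z^\pm).
\end{equation}
Differentiating \eqref{sys} in time and testing with $\dot W$, we find
$$\frac12\frac d{dt}\norm{\dot W}^2+\nu\norm{\curl\dot u}^2+\eta\norm{\curl\dot b}^2=\frac12\sum_\pm\psca{\dot z^\mp\cdot\nabla\dot z^\pm,z^\pm}.$$
Consequently,
\begin{equation}\label{dot}
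\frac d{dt}\norm{\dot W}^2+c\norm{\dot W}_{H^1}^2\lesssim\sum_\pm\norm{|z^\pm||\dot z^\mp|}^2 .
\end{equation}
Only waves travelling in opposite directions are coupled on the right-hand side. This is the structure used in \cite{BSS}.

\subsection{A bilinear estimate}

\begin{lem}\label{le:bil}
Let $I$ be a time interval with $1\leq\mu|I|\leq2$. If $(\dd_t\mp\mu\dd_s)f=\mu F$ and $(\dd_t\pm\mu\dd_s)g=\mu G$ on $I\times\RR^3$, then
$$\int_I\norm{|f||g|}^2dt\lesssim\mu\int_I\big(\norm f_{2,4}^2+\norm F_{2,4}^2\big)dt\int_I\big(\norm g_{2,4}^2+\norm G_{2,4}^2\big)dt .$$
\end{lem}

\begin{proof}
We take the upper signs. Let $f^*(s)=\sup_{t\in I}\norm{f(t,s-\mu t,\cdot)}_{L^4_y}$ and $g^*(s)=\sup_{t\in I}\norm{g(t,s+\mu t,\cdot)}_{L^4_y}$. Integration along the characteristics gives $\norm{f^*}_{L^2}^2\lesssim\mu\int_I(\norm f_{2,4}^2+\norm F_{2,4}^2)\,dt$, and similarly for $g^*$. The left-hand side of the stated inequality is at most
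\[\iint f^*(s+\mu t)^2\,g^*(s-\mu t)^2\,ds\,dt=(2\mu)^{-1}\norm{f^*}^2_{L^2}\norm{g^*}^2_{L^2}.\qedhere\]
\end{proof}

We apply this lemma to regularizations of $z^\pm$ and $\dot z^\mp$. In the rest of this subsection, we assume \eqref{init}, \eqref{boot} and $\sigma\leq1$. Let $\delta\in[\ee,1]$ and $r=\ee/\delta$. Let $J$ be the convolution on $\RR^3$ with a smooth, even, compactly supported mollifier at scale $r$. It is bounded on all the spaces $L^p_sL^q_y$, and by Young's inequality it maps $L^p_sL^{4/3}_y\to L^p_sL^2_y\to L^p_sL^4_y\to L^p_sL^\infty_y$ with norm $\lesssim r^{-1/2}$ at each step. Finally, let $R=(1+\ee^2A_1)^{-1}$.

\begin{lem}\label{le:f}
The function $f=J(z^\pm)_i$ solves $(\dd_t\mp\mu\dd_s)f=\mu F$, with $\norm f_{2,4}+\norm F_{2,4}\leq m(t)$, where
$$\int_0^Tm^4\,dt\leq CM^4+C_*\delta^4,\qquad\ee\,m^2\leq C_*\delta .$$
The constants $C_*$ do not depend on $\delta$.
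\end{lem}

\begin{proof}
By \eqref{Els}, $F$ is the sum of $\ee^2J(E^\pm)_i$ and of mollified localizations of $z^\pm$, $Sz^\pm$ and $Kb$. One of these uses $\dd_h\chi_i$ in place of $\chi_i$. By \eqref{A1}, these localizations and $f$ itself have $L^2_sL^4_y$ norms $\lesssim\min\{(M\norm W_{H^1})^{1/2},r^{-1/2}M\}$.

We estimate $J(E^\pm)_i$ by duality. Its integral against a function of norm one in $L^2_sL^{4/3}_y$ equals $\psca{E^\pm,\varphi}=\psca{E^\pm,\PP\varphi}$, for some $\varphi$ such that $\norm\varphi+r\norm\varphi_{H^1}\lesssim r^{-1/2}$. By \eqref{Green}, the trace inequality and Lemma \ref{le:first},
\begin{align*}
\ee^2\norm{J(E^\pm)_i}_{2,4}&\lesssim\ee^2r^{-3/2}\big(\norm W_{H^1}+\norm W_{L^4}^2\big)+\ee^2r^{-1}\big(\norm W_{H^1}\norm W_{H^2}\big)^{1/2}\\
&\leq C_*\delta\norm W_{H^1}^{1/2}.
\end{align*}
We take $m=C\min\{(M\norm W_{H^1})^{1/2},r^{-1/2}M\}+C_*\delta\norm W_{H^1}^{1/2}$, and conclude with \eqref{init} and \eqref{H1}.
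\end{proof}

\begin{lem}\label{le:g}
The function $g=(R\dot z^\pm)_i$ solves $(\dd_t\mp\mu\dd_s)g=\mu G$, with
$$\norm g_{2,4}+\norm G_{2,4}\lesssim\omega:=\big(\norm{\dot W}\norm{\dot W}_{H^1}\big)^{1/2}+\ee^{1/2}\norm{\dot W}_{H^1}.$$
\end{lem}

\begin{proof}
Write $v=\dot z^\pm$ and $w=Rv$. From \eqref{Els}, we get
$$\mu^{-1}(\dd_t\mp\mu\dd_h)w=\mp Sw\pm(RX-XR)v+RK\dot b+\ee^2R\dot E^\pm .$$
By \eqref{A1}, every $\varphi\in H^1$ satisfies
\begin{equation}\label{scale}
\norm\varphi_{2,4}\lesssim\ee^{-1/2}\big(\norm\varphi+\ee\norm\varphi_{H^1}\big).
\end{equation}
Together with Lemma \ref{le:res}, this gives $\norm{v-Rv}_{2,4}\lesssim\omega$. As $\norm v_{2,4}\lesssim\omega$ by \eqref{A1}, we get $\norm w_{2,4}\lesssim\omega$. The same argument applies to $RK\dot b$ and to the term produced by $\dd_h\chi_i$.

Next, $(RX-XR)v=R\big[X(v-w)-\ee^2A_1Xw\big]$, where $Xw\in\VV_1$ and $v-w=\ee^2A_1w$. For $\varphi\in D(A_1)$, we have
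$$\psca{X(v-w)-\ee^2A_1Xw,\varphi}=-\psca{K(v-w),\varphi}-\ee^2\big(\psca{\curl w,\curl X\varphi}+\psca{\curl Xw,\curl\varphi}\big).$$
By \eqref{Lie}, the last bracket defines an element of $\VV_1^*$ of norm $\lesssim\norm w_{H^1}$. So \eqref{scale} and Lemma \ref{le:res} give
$$\norm{(RX-XR)v}_{2,4}\lesssim\ee^{-1/2}\norm{v-w}+\ee^{1/2}\norm w_{H^1}\lesssim\omega .$$
Finally, by \eqref{scale}, Lemma \ref{le:res} and \eqref{prod},
\[\ee^2\norm{R\dot E^\pm}_{2,4}\lesssim\ee^{1/2}\norm{\dot E^\pm}_{\VV_1^*}\lesssim\ee^{1/2}\norm{\dot W}_{H^1}+\ee^{1/6}\norm{\dot W}^{1/3}\norm{\dot W}_{H^1}^{2/3}\lesssim\omega .\qedhere\]
\end{proof}

\begin{prop}\label{pr:dot}
There exists $C_1$, independent of $M,L,N$, with the following property. Assume \eqref{init}, \eqref{boot} and $\sigma\leq1$. If $\delta$ is small enough, depending on $M,L,N$, and $\ee\leq\delta$, then
$$\norm{\dot W(t)}^2\leq M^2\exp\big(C_1M^4+C_*(\delta^2+\sigma^2\delta^{-2/3})\big)\qquad(0\leq t\leq T).$$
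\end{prop}

\begin{proof}
For $t\leq1/\mu$, it is enough to use \eqref{prod}, which gives
\begin{equation}\label{b0}
\norm{|z^\pm||\dot z^\mp|}^2\lesssim\mu^{1/3}\norm{\dot W}^{2/3}\norm{\dot W}_{H^1}^{4/3}.
\end{equation}
For $t>1/\mu$, we write $z=z^\pm$ and $\dot z=\dot z^\mp$, and in each flow box we split
$$z_i\otimes\dot z_i=(z_i-Jz_i)\otimes\dot z_i+Jz_i\otimes(\dot z-R\dot z)_i+Jz_i\otimes(R\dot z)_i=:P_1+P_2+P_3 .$$

Let $\beta=\norm{z_i-Jz_i}_{\infty,3}$. On the one hand, $\beta\lesssim\sigma\ee^{-1/3}$. On the other hand, $\norm{z_i-Jz_i}\lesssim r\norm W_{H^1}$, so \eqref{A2} gives $\beta^6\leq C_*r\norm W_{H^1}^3$. Writing $\beta^6=\beta^2\beta^4$, we obtain
\begin{equation}\label{b1}
\norm{P_1}^2\lesssim\beta^2\norm{\dot W}^{2/3}\norm{\dot W}_{H^1}^{4/3},\qquad\beta^6\leq C_*\sigma^2\delta^{-2/3}\norm W_{H^1}^2 .
\end{equation}
For $P_2$, we use $\norm{Jz_i}_{L^\infty}\lesssim r^{-1/2}\norm W_{\infty,4}$, together with \eqref{H1} and Lemma \ref{le:res}:
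\begin{equation}\label{b2}
\norm{P_2}^2\leq C_*\delta\norm W_{H^1}\norm{\dot W}\norm{\dot W}_{H^1}.
\end{equation}
For $P_3$, we divide $[0,t]$ into intervals of length between $1/\mu$ and $2/\mu$, and we apply Lemmas \ref{le:bil}--\ref{le:g} on each of them. We extend $m$ by zero outside $[0,T]$ and set $\alpha(t')=\mu\int_{t'-2/\mu}^{t'+2/\mu}m^2$. This gives
\begin{equation}\label{b3}
\int_0^t\norm{P_3}^2\lesssim\int_0^t\alpha\big(\norm{\dot W}\norm{\dot W}_{H^1}+\ee\norm{\dot W}_{H^1}^2\big),
\end{equation}
where $\ee\alpha\leq C_*\delta$ and $\int\alpha^2\leq CM^4+C_*\delta^4$.

We integrate \eqref{dot} and insert \eqref{b0}--\eqref{b3}. If $\delta$ is small, the term $\ee\alpha\norm{\dot W}_{H^1}^2$ is absorbed by the dissipation. Young's inequality then gives, for all $t\leq T$,
$$\norm{\dot W(t)}^2\leq M^2+\int_0^t\Gamma\norm{\dot W}^2,\qquad\Gamma=C\mu\mathbf 1_{[0,1/\mu]}+C\alpha^2+C_*(\delta^2+\sigma^2\delta^{-2/3})\norm W_{H^1}^2 .$$
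The result follows from Gronwall's lemma and \eqref{init}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

We choose the constants in the following order. First, let
$$L=2M\exp\big(\tfrac12(C_1M^4+1)\big),\qquad N=2C_0L,$$
where $C_0$ is enlarged if necessary so that $\norm{\dd_hW(0)}<N$. This fixes the constants $C_*$. Next, we take $\delta$ as required in Proposition \ref{pr:dot}, with $C_*\delta^2\leq\frac12$. Then we take $\sigma_0\leq1$ such that $C_*\sigma_0^2\delta^{-2/3}\leq\frac12$. Finally, we let $\mu_0=\max\{\mu_1,M^2,\delta^{-2}\}$, where $\mu_1$ is given by Proposition \ref{pr:conc}.

Let $\mu\geq\mu_0$. By continuity, \eqref{boot} holds for small $T>0$. Whenever it holds on $[0,T]$ with $T<T^*$, Proposition \ref{pr:conc} gives $\sigma\leq\sigma_0$. Propositions \ref{pr:dot} and \ref{pr:par} then improve \eqref{boot} to
$$\norm{\dot W(t)}\leq L/2,\qquad\norm{\dd_hW(t)}\leq N/2\qquad(0\leq t\leq T).$$
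Therefore \eqref{boot} holds on the whole of $[0,T^*)$. By \eqref{H1}, the $H^1$ norm of $W$ stays bounded, so $T^*=\infty$. Since the origin of time was shifted by at most $\mu^{-2}$, we also obtain \eqref{unif}. \qed

\appendix
\section{Technical lemmas}

\subsection{Anisotropic inequalities}

The last inequality below is a variant of the vanishing lemma of P.-L. Lions \cite{Lio}.

\begin{lem}\label{le:aniso}
For $g\in H^1(\RR_s\times\RR^2_y)$, we have
\begin{gather}
\norm g_{2,q}\lesssim\norm g^{2/q}\norm{\nabla g}^{1-2/q}\qquad(q=4,6),\label{A1}\\
\norm g_{\infty,4}^2\lesssim\norm{\nabla g}\norm{\dd_sg},\qquad\norm g_{\infty,3}^6\lesssim\norm g\norm{\nabla g}^2\norm{\dd_sg}^3,\label{A2}\\
\norm g_{\infty,3}^3\lesssim\sup_Q\norm g_{L^2(\RR\times Q)}^{1/2}\norm g_{H^1}^{5/2},\label{A3}
\end{gather}
where $Q$ runs over the unit squares of the integer grid.
\end{lem}

\begin{proof}
For \eqref{A1}, we apply the two-dimensional Gagliardo--Nirenberg inequality for each $s$, and then H\"older's inequality.

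Integration in $s$ gives $\norm g_{\infty,2}^2\leq2\norm g\norm{\dd_sg}$ and $\norm g_{\infty,4}^4\leq4\norm g_{L^6}^3\norm{\dd_sg}$. Now \eqref{A2} follows from $\norm g_{L^6}^3\lesssim\norm{\dd_sg}\norm{\nabla_yg}^2$ and $\norm g_{\infty,3}^6\leq\norm g_{\infty,2}^2\norm g_{\infty,4}^4$.

For \eqref{A3}, we write $\norm{g(s)}_{L^3(Q)}^3\leq\norm{g(s)}_{L^2(Q)}\norm{g(s)}_{L^4(Q)}^2$. The first factor is at most $(2\norm g_{L^2(\RR\times Q)}\norm{\dd_sg})^{1/2}$. The second is $\lesssim\norm g_{H^1(\RR\times Q)}^2$, by the trace theorem. It remains to sum over $Q$.
\end{proof}

\subsection{The Stokes resolvent}

The Els\"asser variables do not vanish on the wall, so smoothing them with the Stokes operator creates a boundary layer. Estimate \eqref{R2} below measures its size.

\begin{lem}\label{le:res}
Let $0<\rho\leq1$ and $R_\rho=(1+\rho^2A_1)^{-1}$. Then
\begin{gather}
\norm{R_\rho f}+\rho\norm{R_\rho f}_{H^1}\lesssim\min\big\{\norm f,\rho^{-1}\norm f_{\VV_1^*}\big\}\qquad(f\in\VV_1^*),\label{R1}\\
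\norm{v-R_\rho v}+\rho\norm{R_\rho v}_{H^1}\lesssim\big(\rho\norm v\norm v_{H^1}\big)^{1/2}\qquad(v\in\VV_2),\label{R2}
\end{gather}
where $\norm f=\infty$ if $f\notin\HH$.
\end{lem}

\begin{proof}
Estimate \eqref{R1} is the energy estimate for the resolvent equation. For \eqref{R2}, let $w=R_\rho v$ and $q^2=\norm{v-w}^2+\rho^2\norm{\curl w}^2$. Since $v-w=\rho^2A_1w$, we have $\norm w_{H^1}\lesssim q/\rho$ and $\norm w_{H^2}\lesssim q/\rho^2$. Applying \eqref{Green} with $\varphi=v-w$, and then the trace inequality, we get
$$q^2=\rho^2\psca{\curl w,\curl v}+\rho^2\int_{\dd\Omega}(\nn\times\curl w)\cdot v\lesssim q\rho\norm v_{H^1}+q\big(\rho\norm v\norm v_{H^1}\big)^{1/2}.$$
We also have $q\lesssim\norm v$ by \eqref{R1}. These two bounds imply \eqref{R2}.
\end{proof}

\subsection{Field lines on the wall}

\begin{lem}\label{le:wall}
Assume {\rm(H1)} and {\rm(H2)}. For $x\in\dd\Omega$, let $\lambda(s)$ be the Jacobian at $x$ of the map $\phi_s:\dd\Omega\to\dd\Omega$. Then the integral of $\lambda^{-2}$ diverges on both half-lines.
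\end{lem}

\begin{proof}
The derivative of $\log\lambda$ is bounded. So it suffices to show that $\liminf\lambda(s)<\infty$ as $s\to+\infty$, the other direction being symmetric.

The form $h\cdot dx$ is closed on $\dd\Omega$ and positive on $h$. Following Tischler \cite{Tis}, we perturb it into a closed form with rational periods. This gives a smooth map $\Theta:\dd\Omega\to\RR/\mathbb Z$ with $\dd_h\Theta>0$. A level set of $\Theta$ is a finite union of circles transverse to $h$, which every orbit meets at bounded time intervals. We may assume that $x$ lies on one of these circles. A power $f$ of the return map is a smooth orientation-preserving diffeomorphism of this circle. At the corresponding return times, $\lambda$ is comparable to $(f^n)'(x)$, uniformly in $n$.

Let $\gamma$ be the total variation of $\log f'$. We use the classical distortion estimates for circle maps \cite[Chapter I]{dMvS}. If the rotation number of $f$ is irrational, Denjoy's inequality gives $(f^{q_n})'\leq e^\gamma$, where the $q_n$ are the denominators of its convergents. If it is rational, we may assume that $f$ has a fixed point, after replacing it by a power. When $x$ is fixed, $f'(x)=1$ by (H2). Otherwise, let $\mathcal I$ be the arc between $x$ and $f(x)$ which contains no fixed point. Its iterates have disjoint interiors, so $(f^n)'(x)\leq e^\gamma|f^n(\mathcal I)|/|\mathcal I|$, which is bounded.
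\end{proof}

\begin{thebibliography}{99}

\bibitem{BMN} A. Babin, A. Mahalov and B. Nicolaenko, \emph{Global regularity of 3D rotating Navier--Stokes equations for resonant domains}, Indiana Univ. Math. J. 48 (1999).

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, \emph{Longtime dynamics of a conductive fluid in the presence of a strong magnetic field}, Trans. Amer. Math. Soc. 305 (1988).

\bibitem{BC} N. Besse and C. Cheverry, \emph{Singular limits of anisotropic weak solutions to compressible magnetohydrodynamics}, arXiv:2506.19784.

\bibitem{CCJL} Y. Cai, X. Cui, F. Jiang and H. Liu, \emph{Small Alfv\'en number limit for the global-in-time solutions of incompressible MHD equations with general initial data}, arXiv:2504.16650.

\bibitem{CL} Y. Cai and Z. Lei, \emph{Global well-posedness of the incompressible magnetohydrodynamics}, Arch. Ration. Mech. Anal. 228 (2018).

\bibitem{CDGG} J.-Y. Chemin, B. Desjardins, I. Gallagher and E. Grenier, \emph{Fluids with anisotropic viscosity}, M2AN Math. Model. Numer. Anal. 34 (2000).

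\bibitem{CDGGbook} J.-Y. Chemin, B. Desjardins, I. Gallagher and E. Grenier, \emph{Mathematical Geophysics}, Oxford University Press, 2006.

\bibitem{DL} G. Duvaut and J.-L. Lions, \emph{In\'equations en thermo\'elasticit\'e et magn\'etohydrodynamique}, Arch. Ration. Mech. Anal. 46 (1972).

\bibitem{EP} A. Enciso and D. Peralta-Salas, \emph{Existence of knotted vortex tubes in steady Euler flows}, Acta Math. 214 (2015).

\bibitem{FT} C. Foias and R. Temam, \emph{Remarques sur les \'equations de Navier--Stokes stationnaires et les ph\'enom\`enes successifs de bifurcation}, Ann. Scuola Norm. Sup. Pisa 5 (1978).

\bibitem{Gui} H. Guillard, \emph{The mathematical theory of reduced MHD models for fusion plasmas}, arXiv:1506.01843.

\bibitem{HXY} L.-B. He, L. Xu and P. Yu, \emph{On global dynamics of three dimensional magnetohydrodynamics: nonlinear stability of Alfv\'en waves}, Ann. PDE 4 (2018).

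\bibitem{HS} M. Higaki and F. Sueur, \emph{A Runge-type theorem by remote forcing for the linearized resistive MHD system}, arXiv:2606.28944.

\bibitem{JRZ} F. Jiang, X. Ren and Y. Zhou, \emph{On global-in-time solutions of incompressible MHD equations with small Alfv\'en numbers}, arXiv:2604.23735.

\bibitem{Lad} O. A. Ladyzhenskaya, \emph{The Mathematical Theory of Viscous Incompressible Flow}, Gordon and Breach, 1969.

\bibitem{Lio} P.-L. Lions, \emph{The concentration-compactness principle in the calculus of variations. The locally compact case, part 2}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 1 (1984).

\bibitem{MNG} A. Mahalov, B. Nicolaenko and F. Golse, \emph{Non blow-up of the 3D ideal magnetohydrodynamics equations for a class of three-dimensional initial data in cylindrical domains}, Zap. Nauchn. Sem. POMI 318 (2004).

\bibitem{dMvS} W. de Melo and S. van Strien, \emph{One-Dimensional Dynamics}, Springer, 1993.

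\bibitem{ST} M. Sermange and R. Temam, \emph{Some mathematical questions related to the MHD equations}, Comm. Pure Appl. Math. 36 (1983).

\bibitem{Tem} R. Temam, \emph{Navier--Stokes Equations}, North-Holland, 1977.

\bibitem{Tis} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).

\bibitem{WZ} D. Wei and Z. Zhang, \emph{Global well-posedness of the MHD equations in a homogeneous magnetic field}, Anal. PDE 10 (2017).

\bibitem{XZ} L. Xu and J. Zhang, \emph{Global existence and stability of viscous Alfv\'en waves in the large-box limit for MHD systems}, arXiv:2505.20086.

\end{thebibliography}

\end{document}
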